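\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
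\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dee}{\,\mathrm{d}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Catlin's conjecture for real denominators and minimal gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\alpha_n)$ be a sequence of real numbers with $\alpha_n\gg n^{3+\delta}$ for some $\delta>0$, and let $\psi_n\in[0,1/2]$ be arbitrary. We prove that $\|\alpha_nx\|<\psi_n$ holds infinitely often either for almost all $x$ or for almost no $x$, and we give an integral test that decides between the two cases. This is an analogue for real denominators of Catlin's conjecture, which Koukoulopoulos and Maynard proved for integers. We also show that the bounds of Rudnick and of Aistleitner, El-Baz and Munsch for the minimal gap of a dilated integer sequence hold for every well-spaced real sequence. In particular, we remove the Lindel\"of Hypothesis from a theorem of Regavim.
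\end{abstract}

\maketitle

\section{Introduction}

Let $\CA\subset\R_{\ge4}$ be a \emph{discrete} set, meaning that it has finitely many elements in each bounded interval, and let $\psi:\CA\to[0,1/2]$. Write $\CK(\CA,\psi)$ for the set of $x>0$ such that the inequality
\begin{equation}\label{eq:main}
\|\alpha x\|<\psi(\alpha)
\end{equation}
has infinitely many solutions $\alpha\in\CA$. Here $\|\cdot\|$ is the distance to $\Z$. When does $\CK(\CA,\psi)$ contain almost every positive number?

For $\CA\subset\N$ the answer is known. Khintchine \cite{Kh} showed that the series $\sum\psi(q)$ decides the matter under a monotonicity assumption, and Duffin and Schaeffer \cite{DS} showed that it does not do so in general. Cassels \cite{Cas} proved that $\CK(\CA,\psi)$ is always null or of full measure. In 1976, Catlin \cite{Cat} conjectured that it has full measure exactly when
\begin{equation}\label{eq:catlin}
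\sum_{q\ge1}\varphi(q)\sup_{n\in\CA,\ q\mid n}\frac{\psi(n)}{n}=\infty .
\end{equation}
Koukoulopoulos and Maynard \cite{KM} deduced this from their proof of the Duffin--Schaeffer conjecture.

Much less is known for real denominators. Lacunary sequences are well understood \cite{Ph}. At the other extreme, Buczolich and Mauldin \cite{BM} showed that there is no zero--one law for the numbers having infinitely many multiples in an arbitrary open set. In between, condition \eqref{eq:catlin} has no meaning, and the zero--one law of Cassels, which uses periodicity in $x$, is not available. To our knowledge, neither a criterion nor a zero--one law has been proved under any hypothesis of polynomial growth. The problem arose again in the work of Aistleitner, El-Baz and Munsch \cite{AEM}, who built a metric theory of minimal gaps on \eqref{eq:catlin} and asked how much of it survives for real sequences.

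Our replacement for \eqref{eq:catlin} involves the following set.

\begin{dfn}[Approximate divisors]
For $\alpha\in\CA$, let $I_\alpha=(\alpha-\psi(\alpha),\alpha+\psi(\alpha))$. The \emph{set of approximate divisors} of $\CA$ is
\[
\CU=\CU(\CA,\psi)=\bigcup_{\alpha\in\CA}\ \bigcup_{m\in\N,\ m\le\sqrt\alpha}\ \frac1m I_\alpha .
\]
We measure subsets $\CS$ of $(1,\infty)$ by $\nu(\CS)=\int_{\CS}\dee y/\log y$.
\end{dfn}

The intervals belonging to a single $\alpha$ have total $\nu$-measure $\asymp\psi(\alpha)$. Thus $\nu(\CU)$ is Khintchine's series, corrected for the overlaps between these intervals.

\begin{maintheorem}\label{thm:criterion}
Let $\CA\subset\R_{\ge4}$ be discrete and let $\psi:\CA\to[0,1/2]$ be any function.
\begin{enumerate}
\item[(a)] If $\nu(\CU)<\infty$, then $\CK(\CA,\psi)$ has measure zero.
\item[(b)] If $\nu(\CU)=\infty$, and $\sum_{\alpha\in\CA}\alpha^{-\kappa}<\infty$ for some $\kappa<1/3$, then $\CK(\CA,\psi)$ contains almost every $x>0$.
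\end{enumerate}
\end{maintheorem}

No spacing or arithmetic condition is imposed on $\CA$. For denser sets, we reach the same conclusion when the divergence of $\nu(\CU)$ is not concentrated on too few scales. The condition below is modelled on Aistleitner's slow divergence theorem \cite{Ai} for integer denominators.

\begin{maintheorem}\label{thm:slow}
Let $\CA$ and $\psi$ be as above, and suppose that $\sum_{\alpha\in\CA}\alpha^{-\kappa}<\infty$ for some $\kappa<1$. Put $\nu_j=\nu\big(\CU\cap(2^{2^j},2^{2^{j+1}}]\big)$. If
\begin{equation}\label{eq:slow}
\sum_{j\ge1}\min\{\nu_j,1/j\}=\infty,
\end{equation}
then $\CK(\CA,\psi)$ contains almost every $x>0$.
\end{maintheorem}

\begin{rems*}
(a) We do not know whether Theorem \ref{thm:criterion}(b) holds for all $\kappa<1$, or for all $1$-spaced sets. The exponent $1/3$ enters only through Lemma \ref{lem:rigid}.

(b) Some sparsity is necessary. Let $(Q_i)$ increase rapidly, let $\CA$ consist of the numbers $Q_i/d$ with $d\in\N$ and $d\le Q_i/(2Q_{i-1})$, and put $\psi(Q_i/d)=2^{-i}/d$. Then \eqref{eq:main} with $\alpha=Q_i/d$ forces $\|Q_ix\|<2^{-i}$, so $\CK(\CA,\psi)$ is null. However, $\nu(\CU)\gg 2^{-i}\sum_d 1/(d\log(Q_i/d))$ for each $i$, and this is unbounded if $Q_i$ grows fast enough.
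\end{rems*}

Hauke-Treuer and Munsch \cite[Theorem 1]{HM}, building on \cite{AEM}, recently proved that $\liminf n\|a_nx\|=0$ almost everywhere for every sequence of distinct integers, and that this rate is optimal for that class. Our theorems give the same rate for real sequences, which need not be increasing.

\begin{maincorollary}\label{cor:rate}
Let $(\alpha_n)$ be real numbers with $|\alpha_m-\alpha_n|\ge1$ for $m\ne n$, and with $\alpha_n\gg n^{1+\delta}$ for some $\delta>0$. Then $\liminf_{n\to\infty}n\|\alpha_nx\|=0$ for almost all $x$.
\end{maincorollary}

We now return to minimal gaps, where we need no growth hypothesis beyond spacing. Given real numbers $a_1<a_2<\cdots$ with $a_{n+1}-a_n\ge1$, put
\[
\delta_N(x)=\min_{n<m\le N}\|(a_m-a_n)x\| .
\]
Let $C_N$ be the largest size of a $1$-spaced subset of $\{a_m-a_n:n<m\le N\}$. Let $E_N$ be the number of solutions to $|a_{n_1}-a_{n_2}-a_{n_3}+a_{n_4}|<1$ with $n_1,\dots,n_4\le N$.

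For integer sequences and almost all $x$, Rudnick \cite{Ru} proved that $\delta_N(x)\le E_N/N^{4-\eps}$ for large $N$. This was improved to $N^\eps/C_N$ in \cite{AEM}, and to $(\log N)^{2+\eps}/C_N$ in \cite{HM}. For real sequences, Regavim \cite{Re} obtained Rudnick's bound under the Lindel\"of Hypothesis, using a method from \cite{AEM2}. When $E_N=N^{2+o(1)}$, his unconditional bound is $N^{-1.2562\ldots+\eps}$, in place of the expected $N^{-2+\eps}$. See also Mahajan \cite{Ma} for partial extensions of \cite{AEM} to real sequences.

\begin{maintheorem}\label{thm:gaps}
Let $(a_n)$ be a real sequence with $a_{n+1}-a_n\ge1$, and let $\eps>0$. For almost all $x$, we have
\[
\delta_N(x)\le\frac{N^\eps}{C_N}\ll\frac{E_N}{N^{4-\eps}}\qquad\text{for all sufficiently large }N.
\]
\end{maintheorem}

Together with the lower bound in \cite[Theorem 1.1]{Re}, this gives $\delta_N(x)=N^{-2+o(1)}$ almost everywhere whenever $E_N=N^{2+o(1)}$. By a theorem of Robert and Sargos \cite{RS}, this applies to $a_n=n^c$ for every real $c\ge2$.

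\subsection{Notation}
The letters $p,q,\ell$ denote primes from now on, and $\Lambda$ is von Mangoldt's function. For $n\in\N$ and $z>0$, we put
\[
L(n;z)=\sum_{\ell\mid n,\ \ell>z}\frac1\ell .
\]
A set is \emph{$1$-spaced} if any two of its elements differ by at least $1$. The \emph{logarithmic length} of an interval with endpoints $0<a<b$ is $\log(b/a)$. We use $\meas$ for Lebesgue measure in any dimension.

\subsection{Ideas behind the proofs}
Put $y=1/x$. Up to a constant factor in $\psi$, inequality \eqref{eq:main} says that some multiple $ny$ lies in $I_\alpha$. The events attached to $\alpha$ and $\beta$ can be strongly correlated when $\alpha/\beta$ is close to a fraction $s/t$ of small height, because all the pairs of multipliers $(gs,gt)$ may then produce overlaps. For integer denominators one removes these overlaps by passing to reduced fractions.

We instead use multipliers $n=mp$, where $m$ is small and $p$ is prime. The factor $m$ is absorbed into the target, which becomes a subset of $\CU$, so all coincidences caused by $m$ are counted once. The factor $p$ causes essentially no further coincidences of this kind, since distinct primes are coprime. Chebyshev's identity shows that these special multipliers already account for a positive proportion of the whole union, and the density of the primes explains the weight $1/\log y$. Multipliers without small prime factors were used to separate sets of multiples by Erd\H os \cite{Er}, and in a real setting by Koukoulopoulos, Lamzouri and Lichtman \cite{KLL}. The use of an upper bound sieve for prime numerators in metric problems follows Harman \cite{Ha1,Ha2}.

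The sieve leaves an Euler product over the primes dividing $st$, as in the overlap estimate of Pollington and Vaughan \cite{PV}. For integers, this product is controlled by the theory of GCD graphs \cite{KM}, which we use in the form given by Hauke-Treuer, Vazquez and Walker \cite{HVW}. Our graph has real vertices, and the ratios along its edges are only close to rational numbers. We show that these rational numbers nevertheless multiply exactly around every cycle of length four. We can then give rational coordinates to the vertices adjacent to a fixed edge. A similar passage to rational coordinates appears in \cite[Section 6]{KLL}, for graphs whose ratios are exactly rational. Counting cycles of length four turns the resulting local bounds into a global one.

For Theorem \ref{thm:gaps} we use the same multipliers. The prime $p$ gives an elementary mean square bound. The variable $m$ then only has to supply some power saving in $\sum m^{it}$, and this is known unconditionally.

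\section{Strategy and key ingredients of the proofs of Theorems \ref{thm:criterion} and \ref{thm:slow}}\label{sec:strategy}

\subsection{First reductions}
Fix $A\ge2$. It suffices to treat $x\in[1/A,A]$. We allow $\psi$ to be any bounded non-negative function, and we let $\CK^*(\psi)$ be the set of $y>0$ having an integer multiple in $I_\alpha$ for infinitely many $\alpha$. If $y=1/x$, then $|ny-\alpha|=y|n-\alpha x|$. Hence, for $x\in[1/A,A]$,
\begin{equation}\label{eq:dual}
y\in\CK^*(\psi/A)\quad\Longrightarrow\quad x\in\CK(\CA,\psi)\quad\Longrightarrow\quad y\in\CK^*(A\psi).
\end{equation}

Fix $\eps\in(0,1/100)$. Put $Y_k=\exp((1+\eps)^k)$ and $\CA_k=\CA\cap[Y_k,Y_{k+1})$, and define
\[
\CD_k=\bigcup_{\alpha\in\CA_k}\bigcup_{m\ge1}\frac1mI_\alpha,\qquad
\CT_k=\bigcup_{\alpha\in\CA_k}\bigcup_{m\le Y_k^{3\eps}}\frac1mI_\alpha,\qquad
\tau_k=\frac{\meas(\CT_k)}{\log Y_k}.
\]
We only consider large $k$, so that $I_\alpha\subset(\alpha/2,2\alpha)$ for $\alpha\in\CA_k$. In Sections \ref{sec:strategy}--\ref{sec:graph}, implied constants may depend on $A$, on $\eps$, and on the parameter $\theta$ chosen below.

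Suppose that each of finitely many open intervals is dilated about its centre by a factor $c\ge1$. Each dilated interval lies in the corresponding dilate of a component of the original union, so the measure of the union grows by a factor of at most $c$. Therefore
\begin{equation}\label{eq:scaling}
\text{replacing $\psi$ by $A\psi$ or $\psi/A$ changes each $\tau_k$ by a factor of at most $A$.}
\end{equation}

\subsection{The convergence case}
The first ingredient says that the size of $\CD_k$ is governed by its top part $\CT_k$.

\begin{lemma}\label{lem:chebyshev}
For large $k$, we have $\meas(\CD_k\cap[1,\infty))\ll\meas(\CT_k)$ and $\meas(\CD_k\cap[1/A,A])\ll\tau_k$.
\end{lemma}

This allows us to express our hypotheses in terms of $\tau_k$.

\begin{lemma}\label{lem:translate}
We have $\nu(\CU)=\infty$ if and only if $\sum_k\tau_k=\infty$. Moreover, \eqref{eq:slow} implies that $\sum_k\min\{\tau_k,1/k\}=\infty$.
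\end{lemma}

\begin{proof}
Let $\CU_k=\CU(\CA_k,\psi)$. For large $k$ we have $\CT_k\subseteq\CU_k\subseteq\CD_k\cap[Y_k^{1/3},Y_k^2]$, so $\nu(\CU_k)\asymp\tau_k$ by Lemma \ref{lem:chebyshev}. Each real number lies in $O(1)$ of the intervals $[Y_k^{1/3},Y_k^2]$, which gives the first claim. Each of these intervals meets $(2^{2^j},2^{2^{j+1}}]$ for $O(1)$ values of $j$, all with $j\asymp k$. Since $t\mapsto\min\{t,1/j\}$ is subadditive, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(a)]
By Lemma \ref{lem:translate} and \eqref{eq:scaling}, the series $\sum\tau_k$ formed with $A\psi$ converges. By Lemma \ref{lem:chebyshev} and the Borel--Cantelli lemma, almost every $y\in[1/A,A]$ lies in only finitely many of the corresponding sets $\CD_k$. Now apply \eqref{eq:dual}.
\end{proof}

\subsection{Constructing the sets $\CS_k$}
We turn to Theorems \ref{thm:criterion}(b) and \ref{thm:slow}. Fix $\theta\in(\kappa,1)$, taking $\theta<1/3$ in the case of Theorem \ref{thm:criterion}(b). Put $\eta=7\eps$, and choose $\eps$ so small that
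\begin{equation}\label{eq:parameters}
10\eta<\theta-\kappa,\qquad\text{and}\qquad 10\eta<1-3\theta\quad\text{if }\theta<1/3 .
\end{equation}

\begin{dfn}[Admissible set]
Given a large number $X$, put $\Delta=X^{-1-\theta}$. A \emph{cell} is an interval $[e^{i\Delta},e^{(i+1)\Delta})$ with $i\in\Z$. A set $\CS\subseteq[X,X^{1+\eta}]$ is \emph{$X$-admissible} if it is a union of cells and its \emph{mass}
\[
\mu=\mu(\CS)=\meas(\CS)/\log X
\]
is at most $1$. For such a set, we write $f_\CS(y)=\#\{p:py\in\CS\}$.
\end{dfn}

Let $b_k=1$ in the case of Theorem \ref{thm:criterion}(b), and $b_k=1/k$ in the case of Theorem \ref{thm:slow}. Replace $\psi$ by $\psi/A$, and then discard every $\alpha$ with $\psi(\alpha)<\alpha^{-\kappa}$. The second step decreases $\tau_k$ by $O(\sum_{\alpha\in\CA_k}\alpha^{-\kappa})$, which is summable in $k$. So, by Lemma \ref{lem:translate} and \eqref{eq:scaling}, we still have $\sum_k\min\{\tau_k,b_k\}=\infty$.

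Put $X_k=Y_k^{1-4\eps}$ and $\Delta_k=X_k^{-1-\theta}$. For large $k$, we have $\CT_k\subseteq[X_k,X_k^{1+\eta}]$, and each interval $m^{-1}I_\alpha$ with $\alpha\in\CA_k$ has logarithmic length at least
\[
\alpha^{-1-\kappa}\ge X_k^{-1-\kappa-2\eta}\ge10\Delta_k .
\]
Thus a component $(a,b)$ of $\CT_k$ has length at least $5b\Delta_k$, and the cells inside it cover all of it except for a set of measure at most $2b\Delta_k$. The cells inside $\CT_k$ therefore cover at least half of $\CT_k$. Each has length at most $X_k^{\eta-\theta}\le1$. Selecting them one at a time, we obtain an $X_k$-admissible set $\CS_k\subseteq\CT_k$ whose mass $\mu_k$ satisfies $\frac12\min\{\tau_k,b_k\}\le\mu_k\le b_k$. In particular,
\begin{equation}\label{eq:masses}
\mu_k\le b_k\qquad\text{and}\qquad\sum_k\mu_k=\infty .
\end{equation}

Write $f_k=f_{\CS_k}$. If $f_k(y)>0$, then $mpy\in I_\alpha$ for some $m$, $p$ and $\alpha\in\CA_k$. In view of \eqref{eq:dual}, both theorems will follow once we show that
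\begin{equation}\label{eq:goal}
\text{for almost every $y\in[1/A,A]$, we have $f_k(y)>0$ for infinitely many $k$.}
\end{equation}

\subsection{The first and second moments}

\begin{lemma}\label{lem:first}
Let $\CS$ be $X$-admissible, and let $1/(2A)\le a<b\le2A$.
\begin{enumerate}
\item[(a)] If $X$ is large in terms of $a$ and $b$, then $\int_a^bf_\CS\ge\frac12\mu\log(b/a)$.
\item[(b)] If $\log(b/a)\ge X^{-1/2}$, then $\int_a^bf_\CS\ll\mu\log(b/a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\int_a^bf_\CS(y)\dee y=\int_\CS\ \sum_{u/b\le p\le u/a}\frac1p\dee u .
\]
For fixed $a$ and $b$, the inner sum is asymptotic to $\log(b/a)/\log u$ by the prime number theorem. This gives (a). The Brun--Titchmarsh inequality gives (b).
\end{proof}

\begin{proposition}\label{prop:second}
Let $X$ be large and let $\CS$ be $X$-admissible. Then
\[
\int_{1/A}^Af_\CS^2\ll\mu+\mu^2\log\log X .
\]
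If $\theta<1/3$, then the integral is $\ll\mu$.
\end{proposition}

\begin{proof}[Deduction of \eqref{eq:goal} from Proposition \ref{prop:second}]
Since $\log\log X_k\le k$, the proposition and \eqref{eq:masses} give $\int_{1/A}^Af_k^2\ll\mu_k$ in both cases. Restrict $k$ to an arithmetic progression along which $\sum\mu_k$ still diverges, with common difference so large that $X_{k'}\ge X_k^4$ whenever $k<k'$ belong to it.

On $[1/A,A]$, the function $f_k$ is a sum of indicator functions of intervals $J\subset[1/(2A),2A]$, each being a cell divided by a prime. These have logarithmic length $\Delta_k\ge X_{k'}^{-1/2}$. Two applications of Lemma \ref{lem:first}(b) yield
\[
\int_{1/A}^Af_kf_{k'}\ll\mu_{k'}\sum_J\meas(J)\le\mu_{k'}\int_{1/(2A)}^{2A}f_k\ll\mu_k\mu_{k'} .
\]
Consequently, if $F$ is a sum of finitely many distinct $f_k$ whose masses add up to a number in $[1,2]$, then $\int_{1/A}^AF^2\ll1$.

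Fix $k_0$, and let $\CB$ be the set of $y\in[1/A,A]$ with $f_k(y)=0$ for all $k\ge k_0$. Given $\delta>0$, choose a finite union of intervals $\CB'\subseteq[1/A,A]$ with $\meas(\CB\triangle\CB')\le\delta$. Form $F$ as above from indices $k\ge k_0$ that are large enough for Lemma \ref{lem:first}(a) to apply to each component of $\CB'$. By the Cauchy--Schwarz inequality,
\[
\frac{\meas(\CB')}{2A}\le\int_{\CB'}F=\int_{\CB'\setminus\CB}F\ll\delta^{1/2}.
\]
Letting $\delta\to0$ shows that $\CB$ is null. As $k_0$ was arbitrary, \eqref{eq:goal} follows.
\end{proof}

\subsection{The overlap estimate and the key proposition}
To prove Proposition \ref{prop:second}, we attach a fraction to each pair of points.

\begin{dfn}[Label of a pair]\label{dfn:label}
Let $u,w\in[X,X^{1+\eta}]$ and put $D=uw\Delta$. Let $s$ be the least positive integer with $\|sw/u\|\le\sqrt D/u$, and let $t$ be the integer nearest to $sw/u$. The \emph{label} of $(u,w)$ is $r(u,w)=s/t$. We also put
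\[
R=R(u,w)=\max\big\{sw\Delta,\ |sw-tu|\big\}.
\]
\end{dfn}

For large $X$ we have $\sqrt D<X/2$, so $t$ is well defined and positive. The minimality of $s$ gives $\gcd(s,t)=1$, and Dirichlet's theorem gives $s\le u/\sqrt D$. Hence
\begin{equation}\label{eq:label}
D\ge X^{1-\theta},\qquad R\le\sqrt D,\qquad st\le X^3 .
\end{equation}
All of these quantities are Borel functions of $(u,w)$.

\begin{lemma}[Overlap estimate]\label{lem:overlap}
Let $X$ be large and let $\CS$ be $X$-admissible. Then
\[
\int_{1/A}^Af_\CS^2\ll\mu+\frac1{(\log X)^2}\iint_{\CS\times\CS}e^{L(st;R)}\dee u\dee w .
\]
\end{lemma}

The last ingredient shows that the integrand is rarely large.

\begin{proposition}\label{prop:key}
Suppose that $\theta<1/3$. Let $X$ be large, let $\CS$ be $X$-admissible, and put
\[
\CE_z=\big\{(u,w)\in\CS\times\CS:\ R\le2z,\ L(st;z)\ge1\big\}.
\]
Then $\meas(\CE_z)\ll z^{-1/3}\mu^{4/3}(\log X)^2$, uniformly for $z\ge1$.
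\end{proposition}

\begin{proof}[Deduction of Proposition \ref{prop:second}]
By \eqref{eq:label}, we have $e^{L(st;R)}\le st/\varphi(st)\ll\log\log X$. With Lemma \ref{lem:overlap}, this proves the first assertion.

Now let $\theta<1/3$, and consider a pair with $L(st;R)\ge1$. Let $i\ge0$ be maximal such that $L(st;2^i)\ge1$. Then $R<2^{i+1}$, so the pair lies in $\CE_{2^i}$. Also $L(st;R)\le1+\sum_{\ell\le2^{i+1}}1/\ell$, so $e^{L(st;R)}\ll i+1$ by Mertens' theorem. Lemma \ref{lem:overlap} and Proposition \ref{prop:key} therefore give
\[
\int_{1/A}^Af_\CS^2\ll\mu+\mu^2+\mu^{4/3}\sum_{i\ge0}(i+1)2^{-i/3}\ll\mu .\qedhere
\]
\end{proof}

The remaining proofs are arranged in the following order.
\begin{itemize}
\item Section \ref{sec:chebyshev} contains the proof of Lemma \ref{lem:chebyshev}, and Section \ref{sec:overlap} that of Lemma \ref{lem:overlap}.
\item Section \ref{sec:graph} establishes Proposition \ref{prop:key}, and with it Theorems \ref{thm:criterion} and \ref{thm:slow}.
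\item Corollary \ref{cor:rate} is deduced in Section \ref{sec:rate}.
\item Section \ref{sec:gaps}, which can be read independently, proves Theorem \ref{thm:gaps}.
\end{itemize}

\section{Sets closed under division}\label{sec:chebyshev}

We prove Lemma \ref{lem:chebyshev} by a continuous form of a standard argument for multiplicative functions (see \cite[Chapter 0]{HT}). Drop the index $k$, and put
\[
v_i=2^{-i}Y^{1-\eps},\qquad M_i=\meas(\CD\cap[v_i,\infty))\qquad(i\ge0).
\]
If $m^{-1}I_\alpha$ meets $[v_0,\infty)$, then $m\le2Y^{2\eps}\le Y^{3\eps}$. Thus $M_0\le\meas(\CT)$.

Let $y\in\CD\cap[v_{i+1},v_i)$, say $ny\in I_\alpha$. Then $n\ge Y/(2v_0)\ge Y^{\eps/2}$, and $dy\in\CD$ for every divisor $d$ of $n$. Therefore
\[
\frac\eps2\log Y\le\log n=\sum_{d\mid n}\Lambda(d)\le\sum_{d\ge2}\Lambda(d)\one_\CD(dy).
\]
Integrating over $y$ and substituting $u=dy$, we find that
\[
\frac\eps2(\log Y)(M_{i+1}-M_i)\le\int_\CD\ \sum_{u/v_i<d\le2u/v_i}\frac{\Lambda(d)}d\dee u .
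\]
The inner sum is $O(1)$ by Chebyshev's estimate, and it vanishes for $u<v_i$. Hence
\[
M_{i+1}-M_i\ll M_i/\log Y .
\]
For $i\le2\log Y$, iteration gives $M_i\ll M_0$, and then $M_{i+1}-M_i\ll M_0/\log Y$. When $Y$ is large, the interval $[1/A,A]$ is covered by $O(1)$ intervals $[v_{i+1},v_i)$ with $i+1\le2\log Y$. Both assertions of the lemma follow.\qed

\section{The overlap estimate}\label{sec:overlap}

We keep the notation of Definition \ref{dfn:label}. Lemma \ref{lem:overlap} rests on the following count of pairs of primes in a thin region.

\begin{lemma}\label{lem:pairs}
For $u,w\in[X,X^{1+\eta}]$, let $N(u,w)$ be the number of pairs of distinct primes $p,q$ with $p\le Au$ and $|qu-pw|\le2AD$. Then
\[
N(u,w)\ll\frac{D}{(\log X)^2}\,e^{L(st;R)} .
\]
\end{lemma}

\begin{proof}
We sort the pairs according to the integer $j=sq-tp$. From the identity
\[
ju=s(qu-pw)+p(sw-tu)
\]
we get $|j|\le2Asw\Delta+A|sw-tu|\le3AR$.

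If $j=0$, then $(p,q)=(s,t)$, since both fractions are reduced. If a prime $\ell$ divides $j$ and $s$, then $p=\ell$, and if it divides $j$ and $t$, then $q=\ell$. So the values $j=0$ and those with $\gcd(j,st)>1$ contribute $O(1+R)$ pairs in total. By \eqref{eq:label}, this is $\ll\sqrt D\ll D/(\log X)^2$.

Fix $j\ne0$ coprime to $st$. The integer solutions of $sq-tp=j$ have the form $(p_0+ns,q_0+nt)$ with $n\in\Z$, for some integers $p_0,q_0$. The condition $0<p\le Au$ confines $n$ to an interval of length $AD/(sw\Delta)$. If $sw\ne tu$, the condition on $qu-pw$ confines $n$ to an interval of length $4AD/|sw-tu|$. In all cases, $n$ lies in an interval of length
\[
G=4AD/R\ge X^{(1-\theta)/2}.
\]
The polynomial $(p_0+ns)(q_0+nt)$ has one root modulo $\ell$ if $\ell\mid jst$, and two roots otherwise. The upper bound sieve \cite[Theorem 2.2]{HR} shows that the number of $n$ in our interval for which both factors are prime is
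\[
\ll\frac{G}{(\log G)^2}\cdot\frac{|j|}{\varphi(|j|)}\cdot\frac{st}{\varphi(st)},
\]
uniformly in the coefficients.

Such $j$ exist only if $3AR\ge1$. In that case, the usual upper bound for sums of non-negative multiplicative functions \cite[Theorem 14.2]{Ko} gives
\[
\sum_{\substack{1\le j\le3AR\\ \gcd(j,st)=1}}\frac j{\varphi(j)}\ll R\prod_{\ell\mid st,\ \ell\le R}\Big(1-\frac1\ell\Big).
\]
Since $GR=4AD$ and $\prod_{\ell\mid st,\,\ell>R}(1-1/\ell)^{-1}\ll e^{L(st;R)}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
Expand $f_\CS^2$ as a sum over pairs $p,q$. By Lemma \ref{lem:first}(b), the terms with $p=q$ contribute $O(\mu)$. After the substitution $u=py$, the other terms contribute
\begin{equation}\label{eq:offdiagonal}
\int_\CS\ \sum_{u/A\le p\le Au}\frac1p\sum_{q\ne p}\one_\CS(qu/p)\dee u .
\end{equation}
Because $\CS$ is a union of cells, we have
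\[
\one_\CS(v)\le\frac1\Delta\int_\CS\one_{|v-w|\le2w\Delta}\,\frac{\dee w}w\qquad(v>0).
\]
If $v=qu/p$ and $p\le Au$, then $|v-w|\le2w\Delta$ implies $|qu-pw|\le2AD$. Hence \eqref{eq:offdiagonal} is at most
\[
A\iint_{\CS\times\CS}\frac{N(u,w)}{uw\Delta}\dee u\dee w ,
\]
and Lemma \ref{lem:pairs} finishes the proof.
\end{proof}

\section{Reduction to rational vertices and proof of Proposition \ref{prop:key}}\label{sec:graph}

\subsection{Graphs with rational vertices}
We need the following refinement of \cite[Proposition 5.4]{KM}. It is the case $f=g=\varphi$, $C=1$, $\eps=1/4$ of \cite[Theorem 1.7]{HVW}.

\begin{theorem}[Hauke-Treuer--Vazquez--Walker]\label{thm:HVW}
Let $\psi_1,\psi_2:\N\to\R_{\ge0}$ be finitely supported, and put $\lambda_i(n)=\psi_i(n)\varphi(n)/n$. For $z\ge1$, let $\mathcal G$ be the set of $(m,n)\in\N^2$ such that
\[
\max\{n\psi_1(m),\,m\psi_2(n)\}\le\gcd(m,n)\qquad\text{and}\qquad L\big(mn/\gcd(m,n)^2;z\big)\ge1 .
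\]
Then, with an absolute implied constant,
\[
\sum_{(m,n)\in\mathcal G}\lambda_1(m)\lambda_2(n)\ll\Big(e^{-z}\sum_m\lambda_1(m)\sum_n\lambda_2(n)\Big)^{3/4}.
\]
\end{theorem}

\begin{lemma}\label{lem:rational}
Let $X\ge3$ and $z\ge1$. Let $(a_\rho)$ and $(b_\sigma)$ be finite families of non-negative weights, each with sum at most $\log X$. Suppose that they are indexed by positive rationals whose numerators and denominators have no prime factor above $X$. Let $\Sigma$ be the sum of $a_\rho b_\sigma$ over the pairs for which the reduced fraction $s/t=\rho/\sigma$ satisfies
\[
\max\{ta_\rho,\,sb_\sigma\}\le z^2\qquad\text{and}\qquad L(st;z)\ge1 .
\]
Then $\Sigma\ll(\log X)^2/z$.
\end{lemma}

\begin{proof}
Let $P$ be a high power of $\prod_{p\le X}p$. Then each of the numbers $P\rho$ and $P\sigma$ is an integer $n$ whose prime factors are exactly the primes up to $X$, so that
\[
\frac{\varphi(n)}n=\Pi:=\prod_{p\le X}\Big(1-\frac1p\Big)\asymp\frac1{\log X}.
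\]
Put $\psi_1(P\rho)=a_\rho/z^2$ and $\psi_2(P\sigma)=b_\sigma/z^2$, and let $\psi_1,\psi_2$ vanish elsewhere. For $m=P\rho$ and $n=P\sigma$, we have $m/\gcd(m,n)=s$ and $n/\gcd(m,n)=t$. So each pair counted by $\Sigma$ gives an element of $\mathcal G$. Theorem \ref{thm:HVW} yields $\Pi^2z^{-4}\Sigma\ll(e^{-z}z^{-4})^{3/4}$. Thus $\Sigma\ll ze^{-3z/4}(\log X)^2$, which is stronger than required.
\end{proof}

\subsection{Cycles of length four}
Assume the hypotheses of Proposition \ref{prop:key}. We write $\CE=\CE_z$, call its elements \emph{edges}, and suppose that $\meas(\CE)>0$.

For an edge, the integer $st\le X^3$ has at least $z$ distinct prime factors. Hence $z\le5\log X$. The inequality $R\le2z$ gives $sw\le2z/\Delta$ and $|sw-tu|\le2z$, and in particular $tu/2\le sw\le2tu$. For large $X$, every edge therefore satisfies
\begin{equation}\label{eq:edge}
s,t\le X^{\theta+\eta},\qquad s\le2X^\eta t,\qquad\Big|\log\frac st-\log\frac uw\Big|\le\frac{4z}{tX}.
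\end{equation}

\begin{lemma}[Labels multiply exactly]\label{lem:rigid}
If $(u_a,w_b)\in\CE$ for all $a,b\in\{0,1\}$, then
\[
r(u_0,w_0)\,r(u_1,w_1)=r(u_0,w_1)\,r(u_1,w_0).
\]
\end{lemma}

\begin{proof}
Write $r(u_a,w_b)=s_{ab}/t_{ab}$, and let $t_*$ be the least of the four denominators. We must show that the integers
\[
P=s_{00}s_{11}t_{01}t_{10}\qquad\text{and}\qquad Q=t_{00}t_{11}s_{01}s_{10}
\]
are equal. The ratios $u_a/w_b$ satisfy the claimed identity, so \eqref{eq:edge} gives $|\log(P/Q)|\le16z/(t_*X)$. Each of $P$ and $Q$ contains one factor from each edge, so \eqref{eq:edge} also gives $P,Q\le2t_*X^{3\theta+4\eta}$.

If $P\ne Q$, then $|\log(P/Q)|\ge1/\max\{P,Q\}$. It would follow that $X\le32zX^{3\theta+4\eta}$. This is false for large $X$, by \eqref{eq:parameters} and the bound $z\le5\log X$.
\end{proof}

\subsection{Completion of the proof}
Fix an edge $(u_0,w_0)$, and let
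\[
\CV=\{u:(u,w_0)\in\CE\},\qquad\CW=\{w:(u_0,w)\in\CE\}.
\]
We claim that
\begin{equation}\label{eq:local}
\meas\big(\CE\cap(\CV\times\CW)\big)\ll(\log X)^2/z .
\end{equation}

Partition $\CV$ and $\CW$ into the finitely many classes
\[
\CV_\rho=\{u\in\CV:r(u,w_0)=\rho\},\qquad
\CW_\sigma=\Big\{w\in\CW:\frac{r(u_0,w_0)}{r(u_0,w)}=\sigma\Big\},
\]
and put $a_\rho=\meas(\CV_\rho)$ and $b_\sigma=\meas(\CW_\sigma)$. These weights satisfy the hypotheses of Lemma \ref{lem:rational}, by \eqref{eq:edge} and because $\meas(\CS)\le\log X$.

Suppose that $\CV_\rho\times\CW_\sigma$ contains an edge, and write $\rho/\sigma=s/t$ in lowest terms. By Lemma \ref{lem:rigid}, every edge $(u,w)$ in this product has the label $s/t$. Hence $L(st;z)\ge1$, and all these edges lie in the strip $|sw-tu|\le2z$. Fubini's theorem gives
\begin{equation}\label{eq:strip}
\meas\big(\CE\cap(\CV_\rho\times\CW_\sigma)\big)\le\min\Big\{a_\rho b_\sigma,\ \frac{4za_\rho}s,\ \frac{4zb_\sigma}t\Big\}.
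\end{equation}
If $\max\{ta_\rho,sb_\sigma\}>z^2$, then the right side of \eqref{eq:strip} is at most $4a_\rho b_\sigma/z$. Such pairs $(\rho,\sigma)$ contribute at most $4(\log X)^2/z$ in total. Lemma \ref{lem:rational} bounds the contribution of the other pairs, and \eqref{eq:local} follows.

Finally, let $C$ be the measure of the set of $(u_0,u_1,w_0,w_1)\in\CS^4$ for which all four pairs $(u_a,w_b)$ are edges. Two applications of the Cauchy--Schwarz inequality bound $C$ from below, and integrating \eqref{eq:local} over $(u_0,w_0)\in\CE$ bounds it from above:
\[
\frac{\meas(\CE)^4}{\meas(\CS)^4}\le C\ll\meas(\CE)\,\frac{(\log X)^2}z .
\]
Since $\meas(\CS)=\mu\log X$, we obtain $\meas(\CE)^3\ll\mu^4(\log X)^6/z$. This proves Proposition \ref{prop:key}, and hence Theorems \ref{thm:criterion} and \ref{thm:slow}.\qed

\section{Proof of Corollary \ref{cor:rate}}\label{sec:rate}

We bound $\nu(\CU)$ from below by sifting up to a power of the number of denominators, as is done for integers in \cite{AEM,HM}.

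\begin{lemma}\label{lem:lower}
Let $K$ be large, let $\CB\subset\R_{\ge4}$ be a $1$-spaced set with at most $K$ elements, and let $\psi:\CB\to[0,1/2]$. Then
\[
\nu\big(\CU(\CB,\psi)\big)\gg\frac1{\log K}\sum_{\alpha\in\CB}\psi(\alpha).
\]
\end{lemma}

\begin{proof}
Let $U_\alpha$ be the union of the intervals $m^{-1}I_\alpha$ over those $m\le\sqrt\alpha$ that have no prime factor $\le K^2$, including $m=1$. These intervals are disjoint, and $\nu(m^{-1}I_\alpha)\asymp\psi(\alpha)/(m\log\alpha)$. The sum of $1/m$ over such $m$ is at least
\[
\prod_{p\le K^2}\Big(1-\frac1p\Big)\sum_{n\le\sqrt\alpha}\frac1n\gg\frac{\log\alpha}{\log K}.
\]
Thus $\nu(U_\alpha)\gg\psi(\alpha)/\log K$.

Let $\beta<\alpha$ be elements of $\CB$, and suppose that one of the intervals $m^{-1}I_\alpha$ in $U_\alpha$ meets $n^{-1}I_\beta$. Since $I_\beta$ lies to the left of $I_\alpha$, we have $n<m$. Also $|n\alpha-m\beta|<(m+n)/2<m$, so that $|n/m-\beta/\alpha|<1/\alpha$. As $m\le\sqrt\alpha$, this leaves at most two possibilities for the number $n/m$. Its reduced denominator divides $m$ and exceeds $1$, so it exceeds $K^2$. Summing over the multiples $m$ of these denominators gives $\nu(U_\alpha\cap U_\beta)\ll\psi(\alpha)/K^2$.

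For large $K$, the part of $U_\alpha$ outside $\bigcup_{\beta<\alpha}U_\beta$ therefore still has $\nu$-measure $\gg\psi(\alpha)/\log K$. Now sum over $\alpha$.
\end{proof}

To prove the corollary, discard the finitely many $\alpha_n<4$, fix $c\in(0,1/2]$, and put $\psi(\alpha_n)=c/n$. It suffices to show that \eqref{eq:main} has infinitely many solutions for almost all $x>0$.

Split the indices $n\in(2^{2^i},2^{2^{i+1}}]$ into those with $\alpha_n>n^4$ and those with $\alpha_n\le n^4$. On at least one of the two parts we have $\sum1/n\gg2^i$. By Lemma \ref{lem:lower}, the set of approximate divisors of that part has $\nu$-measure $\gg c$ when $i$ is large.

Suppose that this holds for the first part for infinitely many $i$. The corresponding sets escape to infinity, so $\CA'=\{\alpha_n:\alpha_n>n^4\}$ satisfies $\nu(\CU(\CA',\psi))=\infty$. Theorem \ref{thm:criterion}(b) then applies to $\CA'$ with $\kappa=3/10$.

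Otherwise, it holds for the second part for all large $i$. There we have $n\le\alpha_n\le n^4$, so the approximate divisors lie in $(2^{2^{i-2}},2^{2^{i+4}}]$. Hence, for every large $i$, some $j\in[i-2,i+3]$ has $\nu_j\gg c$. This gives \eqref{eq:slow}, and Theorem \ref{thm:slow} applies with any $\kappa\in(1/(1+\delta),1)$.\qed

\section{Proof of Theorem \ref{thm:gaps}}\label{sec:gaps}

The theorem is a consequence of the following estimate for finite sets.

\begin{proposition}\label{prop:uniform}
Let $\eps\in(0,1)$ and $A\ge2$. There is $c=c(\eps)>0$ such that, for every $1$-spaced set $\CZ\subset\R_{\ge1}$ with $K$ elements, the set
\[
\CB=\big\{x\in[1/A,A]:\ \|zx\|>K^{-1+\eps}\text{ for all }z\in\CZ\big\}
\]
has measure $O_{\eps,A}(K^{-c})$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{thm:gaps}]
We have $N-1\le C_N\le N^2$, and $C_N$ is non-decreasing. For each $i$, take the least $N$ with $C_N\ge2^i$, and choose a $1$-spaced set of $2^i$ differences $a_m-a_n$ with $n<m\le N$. Apply the proposition to these sets. By the Borel--Cantelli lemma, for almost all $x$ and all large $N$ we have
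\[
\delta_N(x)\le(C_N/2)^{-1+\eps}\le2N^{2\eps}/C_N .
\]
Since $\eps$ is arbitrary, this gives the first inequality. The positive differences meet at most $2C_N$ of the intervals $[j,j+1)$ with $j\in\Z$. So $\binom N2^2\le2C_NE_N$ by the Cauchy--Schwarz inequality, which gives the second.
\end{proof}

To prove Proposition \ref{prop:uniform}, we may assume that $K$ is large. Implied constants now depend on $\eps$ and $A$. Put $k=\lceil2/\eps\rceil$ and $B=2k+1$.

\subsection{The case of large elements}
Suppose first that $\CZ_1=\CZ\cap(K^B,\infty)$ has at least $K/2$ elements. Let $J=\lceil K^{1-\eps}\rceil$. Selberg's construction \cite[Chapter 1]{Mo} gives a real trigonometric polynomial $\sum_{|j|\le J}c_je^{2\pi ij\xi}$ with $c_0\ge1/J$ and $|c_j|\le3/J$, which is non-positive when $\|\xi\|>1/J$. Summing it over $\xi=zx$ with $z\in\CZ_1$, we find that
\[
\bigg|\sum_{z\in\CZ_1}\sum_{j=1}^Jc_je^{2\pi ijzx}\bigg|\ge\frac K{4J}\qquad(x\in\CB).
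\]
Square this, and integrate against an integrable majorant of $\one_{[-A,A]}$ whose Fourier transform is supported in $[-1,1]$. We obtain
\[
\meas(\CB)\ll\frac1{K^2}\sum_{z,z'\in\CZ_1}H(z,z'),\qquad H(z,z')=\#\{1\le j,j'\le J:|jz-j'z'|\le1\}.
\]
The matrix $H$ is symmetric, so the last sum is at most $K(\tr H^{2k})^{1/(2k)}$.

The trace counts the solutions of $|j_iz_{i-1}-j_i'z_i|\le1$ for $1\le i\le2k$, with $z_{2k}=z_0$. Multiplying these relations gives $\prod j_i/\prod j_i'=1+O(K^{-B})$. Both products are integers of size at most $K^{2k}$, so they are equal. By the divisor bound, there are $O(J^{2k}K)$ choices for the $j_i$ and $j_i'$. Given these, there are at most $K$ choices for $z_0$, and at most three for each subsequent $z_i$. Hence $\tr H^{2k}\ll J^{2k}K^2$, and
\[
\meas(\CB)\ll JK^{-1+1/k}\ll K^{-\eps/2}.
\]

\subsection{The case of elements of polynomial size}
In the remaining case, there is some $X\in[1,K^B]$ such that $\CZ_1=\CZ\cap[X,2X)$ has $K_1\gg K/\log K$ elements. Note that $K_1\le2X$. Put
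\[
M=K^{\eps/4},\qquad Y=X/M,\qquad T=K_1Y/M,
\]
so that
\begin{equation}\label{eq:T}
M\le T\le\min\{2Y^2,K_1Y\}\qquad\text{and}\qquad X/T=M^2/K_1\ll K^{-1+\eps/2}\log K .
\end{equation}
Let $\CP$ be the set of primes in $(Y,2Y]$, and define
\[
g(v)=\frac T{2K_1|\CP|}\sum_{z\in\CZ_1}\sum_{p\in\CP}\one_{|v-\log(p/z)|\le1/T},\qquad
h(v)=\frac1M\sum_{M/(10A)<m\le10AM}g(v-\log m).
\]
The function $g$ is a probability density supported in $[-\log M-1,-\log M+1]$. If $x\in[1/A,A]$ and $h(\log x)>0$, then $|zx-mp|\ll X/T$ for some $z,m,p$. By \eqref{eq:T}, it follows that
\begin{equation}\label{eq:vanish}
h(\log x)=0\qquad(x\in\CB).
\end{equation}

We first bound $\|g\|_2$ by counting the quadruples with $|\log(p/z)-\log(p'/z')|\le2/T$. If $p=p'$, then $|z-z'|\ll X/T$, so $z=z'$. The fractions $p/p'$ with $p\ne p'$ are distinct and at least $1/(4Y^2)$ apart, so each pair $(z,z')$ admits $O(1+Y^2/T)$ of them. Using \eqref{eq:T} and $|\CP|\gg Y/\log K$, we get
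\begin{equation}\label{eq:g}
\|g\|_2^2\ll\frac T{K_1^2|\CP|^2}\Big(K_1|\CP|+\frac{K_1^2Y^2}T\Big)\ll(\log K)^2 .
\end{equation}

Next, let $\omega$ be the uniform probability density on $[-M^{-1/2},M^{-1/2}]$. If $|v|\le\log A$ and $g(v')>0$, then $e^{v-v'}\in[M/(eA),eAM]$. There are then $\gg M^{1/2}$ integers $m$ in our range with $|v-v'-\log m|\le M^{-1/2}$. Thus $(h*\omega)(v)\gg1$ for $|v|\le\log A$. Comparing this with \eqref{eq:vanish}, and writing $\widehat g(t)=\int g(v)e^{itv}\dee v$, we deduce from Plancherel's theorem that
\begin{equation}\label{eq:plancherel}
\meas(\CB)\ll\|h-h*\omega\|_2^2\ll\int_\R|\widehat g(t)|^2\,|\sigma(t)|^2\,|1-\widehat\omega(t)|^2\dee t,
\end{equation}
where $\sigma(t)=M^{-1}\sum_{M/(10A)<m\le10AM}m^{it}$.

We always have $\sigma(t)\ll1$ and $|1-\widehat\omega(t)|\le\min\{2,|t|M^{-1/2}\}$. We also use the following consequence of van der Corput's derivative tests (see \cite[Chapter 8]{IK}). For each $C$, there is $c_1>0$ such that
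\[
\sum_{N<m\le N'}m^{it}\ll_CN^{1-c_1}\qquad\big(N\le N'\le2N,\quad N^{1/5}\le|t|\le N^C\big).
\]
Since $T\le M^{O_\eps(1)}$, this gives a power saving for $\sigma(t)$ when $M^{1/4}\le|t|\le T^3$. For $|t|\le M^{1/4}$, we have $|1-\widehat\omega(t)|\le M^{-1/4}$. So there is $c_2=c_2(\eps)>0$ with
\[
\sigma(t)(1-\widehat\omega(t))\ll M^{-c_2}\qquad(|t|\le T^3).
\]
For $|t|>T^3$, we use the bound $|\widehat g(t)|\le T/|t|$. Inserting these estimates and \eqref{eq:g} into \eqref{eq:plancherel}, we conclude that
\[
\meas(\CB)\ll M^{-2c_2}(\log K)^2+T^{-1}\ll K^{-c}
\]
for some $c=c(\eps)>0$. This proves Proposition \ref{prop:uniform}, and hence Theorem \ref{thm:gaps}.\qed

\end{document}
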